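# Tight Regret Bounds for Adversarial Linear Bandits with Strongly Convex Constraints

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine the minimax regret of adversarial linear bandits up to absolute constants. In dimension $d$ with horizon $T$, the known bounds were $\Omega(d\sqrt T)$ and $O(d\sqrt{T\log T})$. We prove that the logarithm is necessary: for all $d\ge2$ and $T\ge1$, the minimax regret has order $\min\{T,d\sqrt{T\log(e+T/d^2)}\}$. On the Euclidean ball it has order $\min\{T,\sqrt{dT\log(e+T/d)}\}$. The logarithm comes from the Lagrange multiplier of a strongly convex constraint, which an adversary can raise in stages. We also show that every origin-symmetric strongly convex action set has minimax regret of order $\sqrt{dT\log T}$ for $T\ge d^4$, with constants depending only on its modulus of strong convexity.

## 1 Introduction

This paper concerns linear optimization over a compact set $\mathcal X\subset\mathbb R^d$ with bandit feedback. An adversary fixes vectors $r_1,\dots,r_T$ such that $|\langle r_t,x\rangle|\le1$ on $\mathcal X$. In round $t$, a randomized learner chooses $x_t\in\mathcal X$ and observes only $y_t=\langle r_t,x_t\rangle$. The minimax regret is

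$$
R_T(\mathcal X)=\inf_{\text{learner}}\ \sup_{r_1,\dots,r_T}\ \max_{x\in\mathcal X}\ \mathbb E\sum_{t=1}^T\langle r_t,x-x_t\rangle. \tag{1}
$$

Let $R_{T,d}$ be its supremum over compact sets in $\mathbb R^d$.

Dani, Hayes and Kakade [6] proved a lower bound of order $d\sqrt T$ for $R_{T,d}$. Bubeck, Cesa-Bianchi and Kakade [4] proved the upper bound $O(d\sqrt{T\log T})$, which was later extended to adaptive adversaries [17]. On the Euclidean ball, [4] obtained $O(\sqrt{dT\log T})$, against a folklore lower bound of order $\sqrt{dT}$. Recent work gives high-probability guarantees on the ball [12] and oracle-efficient algorithms [15], but the rates are still stated up to logarithms.

A polytope with $N$ vertices admits regret $O(\sqrt{dT\log N})$, so no fixed polytope can force the factor $\sqrt{\log T}$. This points to curved sets, where curvature has mainly been used to help the learner. Kerdreux et al. [8] gave upper bounds for certain strongly convex sets and left lower bounds open. We therefore ask: *Is the factor $\sqrt{\log T}$ necessary, and what is the minimax regret under a strongly convex constraint?*

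**Key intuitions.** Our arguments can be interpreted through an idea of Lin and Deng [11] in offline optimization. A $\mu$-strongly convex constraint with multiplier $\lambda$ gives the Lagrangian curvature $\lambda\mu$, even if the objective has none. They exploit this by estimating the multiplier progressively and keeping it away from zero.

In problem (1), the multiplier is the norm of the reward vector, so the adversary controls it. At multiplier $\lambda$, missing the best action by a distance $\phi$ costs about $\lambda\phi^2$ per round. The statistical difficulty of locating that action also depends only on $\lambda\phi^2$. By raising $\lambda$ and shrinking $\phi$ together, the adversary poses about $\log T$ equally hard problems in succession. Their solutions converge geometrically, so one fixed action does well on all of them.

**Applications to norm-constrained bandits.** For $\ell_p$ balls with $1<p\le2$, Bubeck, Cohen and Li [5] proved the bound $2^{6/(p-1)}\sqrt{dT\log T}$. The general bound in [8] requires a smooth boundary and involves the ratio of the radii of a circumscribed cube and an inscribed ball. That ratio can grow polynomially in $d$. Our results give the exact order in $d$ and $T$ for both $\ell_p$ and Schatten-$p$ balls, with upper constant $2/\sqrt{p-1}$.

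**Contributions.** First, we give an algorithm with regret at most $2\sqrt{dT\log(e+T/d)/\mu}$ on every symmetric $\mu$-strongly convex body. No other geometric parameter enters.

Second, we construct a multi-stage adversary that determines $R_{T,d}$ and the regret on the Euclidean ball for all $d\ge2$ and $T\ge1$. This closes both logarithmic gaps left by [4].

Third, we prove a lower bound of order $\sqrt{dT\log T}$ for each individual symmetric strongly convex body. This answers the lower-bound question of [8]. All our hard instances satisfy the reward bound surely.

**Outline.** Section 2 collects the geometric facts. Sections 3, 4 and 5 present the three contributions, and Section 6 concludes. Complete proofs are in the appendix.

## 2 Preliminaries

We write $|\cdot|$ for the Euclidean norm, $B^d$ for its unit ball, and $\Lambda(s)=\log(e+s)$. The letters $c,C$ denote positive absolute constants, and $\asymp$ means equality up to such constants. We write $I$ for mutual information, $\mathrm{KL}$ for relative entropy, and $H^2(P,Q)=\int(\sqrt{dP}-\sqrt{dQ})^2$.

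**Assumption 1.** The action set is $K=\{x:g(x)\le0\}$, where $g(x)=\frac12(\|x\|^2-1)$ for a norm $\|\cdot\|$ on $\mathbb R^d$. The function $g$ is $\mu$-strongly convex with respect to this norm, with $0<\mu\le1$.

**Remark 1.** Up to the value of the modulus, this is the usual strong convexity of a symmetric body in its own norm. The $\ell_p$ and Schatten-$p$ balls with $1<p\le2$ satisfy it with $\mu=p-1$ [3].

Let $\|\cdot\|_*$ be the dual norm and $F=\frac12\|\cdot\|_*^2$. By the duality of strong convexity and smoothness [7], $F$ is differentiable and

$$
F(\theta+v)\le F(\theta)+\langle\nabla F(\theta),v\rangle+\frac{\|v\|_*^2}{2\mu},\qquad \|\nabla F(\theta)\|=\|\theta\|_*. \tag{2}
$$

The curvature supplied by the multiplier takes the following form. Propositions 1 and 2 are proved in Appendix D.

**Proposition 1.** Under Assumption 1, let $\lambda=\|\theta\|_*>0$ and let $x(\theta)$ maximize $\langle\theta,\cdot\rangle$ on $K$. Then $\lambda$ is a Lagrange multiplier for this problem, and

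$$
\langle\theta,x(\theta)-x\rangle\ge\frac{\lambda\mu}{2}\|x-x(\theta)\|^2\qquad(x\in K).
$$

Both $R_T(K)$ and $\mu$ are invariant under invertible linear maps. We therefore assume that $B^d$ is the ellipsoid of largest volume in $K$. John's theorem [2] then gives $K\subset\sqrt d\,B^d$, together with points $u_i\in\partial K$ and weights $c_i>0$ such that

$$
|u_i|=1,\qquad\sum_i c_iu_iu_i^\top=I_d,\qquad\sum_i c_i=d. \tag{3}
$$

**Proposition 2.** In this position, $|\theta|\le\|\theta\|_*\le\sqrt d\,|\theta|$ and $\|u_i\|_*=1$. A standard Gaussian vector $\Gamma$ satisfies $\mathbb E\|\Gamma\|_*^2\le d/\mu$.

We also use a known upper bound ([4], see also [9, Chapter 27]): every set $\mathcal X$ of $N$ points in $\mathbb R^d$ satisfies

$$
R_T(\mathcal X)\le2\sqrt{3dT\log N}. \tag{4}
$$

For lower bounds, we draw the reward sequence and a comparator $X\in\mathcal X$ before the game starts. By conditioning on the learner's random seed, it suffices to bound $\mathbb E\sum_t\langle r_t,X-x_t\rangle$ from below for every deterministic learner.

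## 3 Exploration with progressive multiplier estimation

Suppose $S$ estimates the cumulative reward vector. The Lagrangian $\langle S,x\rangle-\lambda g(x)$ has maximum $F(S)/\lambda+\lambda/2$, attained at $\nabla F(S)/\lambda$. Lin and Deng separate the multiplier from zero by a cut. We use a logarithmic barrier, which has a similar effect:

$$
\Phi(S)=\min_{\lambda>0}\Big\{\frac{F(S)}{\lambda}+\frac\lambda2-a\log\lambda\Big\}. \tag{5}
$$

The minimizer is $\lambda=a+\sqrt{a^2+\|S\|_*^2}$.

> **Algorithm 1.** Given $a>0$, set $S_0=0$. For $t=1,\dots,T$:
>
> 1. Set $\lambda_t=a+\sqrt{a^2+\|S_{t-1}\|_*^2}$, $\ \gamma_t=a/\lambda_t$ and $z_t=\nabla F(S_{t-1})/\lambda_t$.
> 2. With probability $1-\gamma_t$, play $x_t=z_t/(1-\gamma_t)$ and set $\hat r_t=0$.
> 3. Otherwise draw $i$ with probability $c_i/d$, play $x_t=\pm u_i$ with a uniform sign, and set $\hat r_t=(d/\gamma_t)y_tx_t$.
> 4. Set $S_t=S_{t-1}+\hat r_t$.

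A larger multiplier gives more curvature, which allows a noisier estimate and hence less exploration. Appendix E proves the resulting guarantee.

**Theorem 1.** Under Assumption 1, Algorithm 1 with $a=\frac12\sqrt{dT/(\mu\Lambda(T/d))}$ plays in $K$ and has regret at most

$$
2\sqrt{dT\Lambda(T/d)/\mu}.
$$

**Remark 2.** On the Euclidean ball, this is a variant of the barrier methods and sampling schemes in [1, 4]. John's theorem was used for exploration in [4], through the circumscribed ellipsoid. Using the contact points of the inscribed ellipsoid is what removes the ratio of radii in [8].

## 4 A multi-stage adversary

Our main result gives the worst-case regret and the regret on the ball.

**Theorem 2.** For all $d\ge2$ and $T\ge1$,

$$
R_{T,d}\asymp\min\Big\{T,\ d\sqrt{T\Lambda(T/d^2)}\Big\},\qquad
R_T(B^d)\asymp\min\Big\{T,\ \sqrt{dT\Lambda(T/d)}\Big\}.
$$

For $d\ge3$, the first rate is attained by the single set $\{1\}\times B^{d-1}$ at every horizon.

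**The hidden directions.** Fix integers $k,J,n\ge1$ with $Jn\le T$, and a number $\beta>0$. Put

$$
\phi_j=4^{1-j},\qquad\lambda_j=\beta/\phi_j^2\qquad(1\le j\le J).
$$

Fix a unit vector $\theta_0\in\mathbb R^{k+1}$, and draw $\omega_1,\dots,\omega_J$ independently and uniformly from $\{\pm1\}^k$. Define the unit vectors

$$
\theta_j=\sqrt{1-\phi_j^2}\ \theta_{j-1}+\frac{\phi_j}{\sqrt k}\sum_{i=1}^k\omega_{j,i}e_{j,i}, \tag{6}
$$

where $e_{j,1},\dots,e_{j,k}$ is an orthonormal basis of $\theta_{j-1}^\perp$ determined by $\theta_{j-1}$.

**The rewards.** The first $Jn$ rounds form $J$ stages of length $n$, and later rewards are zero. Let $\zeta(z)=\cos^2(\pi z/2)$, a probability density on $[-1,1]$. All coordinates of the noise variables $Z_t$ are independent with density $\zeta$.

| Action set | $k$ | Reward in stage $j$ | Comparator | Noise level $\nu$ |
|---|---|---|---|---|
| $B^d$ | $d-1$ | $\lambda_j\theta_j+Z_t/(2\sqrt d)$, with $Z_t\in\mathbb R^d$ | $\theta_J$ | $1/(\pi\sqrt d)$ |
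| $\{1\}\times B^{d-1}$ | $d-2$ | $(Z_t/2,\ \lambda_j\theta_j)$, with $Z_t\in\mathbb R$ | $(1,\theta_J)$ | $1/\pi$ |

**Proposition 3.** Suppose $\beta\le\min\{k\nu/\sqrt{40n},\ 16^{1-J}/2\}$. In both cases the rewards are admissible, and every learner has expected regret at least $Jn\beta/6$.

Each stage thus costs order $k\nu\sqrt{T/J}$, and the stages together cost order $k\nu\sqrt{TJ}$. Appendix F proves Proposition 3 and Theorem 2.

**Remark 3.** In the second case, the comparator takes at most $N=2^{(d-2)J}$ values. The bound remains valid when the learner is restricted to these values. By Appendix F.2, the regret is then at least $c\sqrt{dT\log N}$ whenever $512^{J-1}\le T/d^2$. Hence (4) is sharp even for sets much larger than $2^d$.

## 5 A lower bound for every strongly convex constraint

The construction (6) uses rotational symmetry. The next theorem needs only Assumption 1, and its proof is in Appendix G.

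**Theorem 3.** Under Assumption 1, for $d\ge2$ and $T\ge d^4$,

$$
R_T(K)\ge\frac{c\,\mu^2}{\sqrt{\log(2/\mu)}}\sqrt{dT\log T}.
$$

Together with Theorem 1, it gives the following.

**Corollary 1.** Under the same conditions, $R_T(K)$ has order $\sqrt{dT\log T}$, with constants depending only on $\mu$. For fixed $p\in(1,2]$, this applies to the $\ell_p$ ball, and to the Schatten-$p$ ball of $m\times m$ matrices with $d=m^2$.

The proof replaces (6) by successive approximations of the normal at a random boundary point. It also needs bounded noise, since the usual rescaling of Gaussian noise can lose the logarithm we want to prove. We construct bounded distributions whose one-dimensional projections hide their means as well as Gaussians do.

**Proposition 4.** Under Assumption 1, put $\tau^2=\mu/(16d)$ and $\rho=\mu/(40d)$, and fix $\theta$ with $\|\theta\|_*=1$. For $|w|\le\rho$ there are distributions $P^\theta_w$ on $\{\xi:\|\xi\|_*\le3/4\}$, with mean $w$, that have the following property. For $x\ne0$, let $P^\theta_{w,x}$ be the law of $\langle\xi,x\rangle$ under $P_w^\theta$, and put

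$$
\sigma^2(x)=\tau^2|x|^2+\langle\theta,x\rangle^2/16.
$$

Then, for $|w|,|w'|\le\rho$,

$$
\mathbb E_{P_w^\theta}\langle\xi,x\rangle^2\le3\sigma^2(x),\qquad
\mathrm{KL}\big(P^\theta_{w,x}\,\big\|\,P^\theta_{w',x}\big)\le\frac{58\,\langle w-w',x\rangle^2}{\sigma^2(x)}. \tag{7}
$$

## 6 Conclusion

The factor $\sqrt{\log T}$ in adversarial linear bandits is necessary, already on a disk in the plane. The learner can use the multiplier of a strongly convex constraint to reduce exploration, which gives the dimension dependence $\sqrt d$. The adversary can move that multiplier through logarithmically many scales, which gives the horizon dependence $\sqrt{T\log T}$. It remains open to find the sharp dependence on $\mu$, and to characterize all action sets with regret $O(\sqrt T)$.

## References

[1] J. Abernethy and A. Rakhlin. Beating the adaptive bandit with high probability. COLT, 2009.

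[2] K. Ball. An elementary introduction to modern convex geometry. In *Flavors of Geometry*, 1997.

[3] K. Ball, E. Carlen and E. Lieb. Sharp uniform convexity and smoothness inequalities for trace norms. *Invent. Math.*, 1994.

[4] S. Bubeck, N. Cesa-Bianchi and S. Kakade. Towards minimax policies for online linear optimization with bandit feedback. COLT, 2012.

[5] S. Bubeck, M. Cohen and Y. Li. Sparsity, variance and curvature in multi-armed bandits. ALT, 2018.

[6] V. Dani, T. Hayes and S. Kakade. The price of bandit information for online optimization. NIPS, 2007.

[7] S. Kakade, S. Shalev-Shwartz and A. Tewari. Regularization techniques for learning with matrices. *JMLR*, 2012.

[8] T. Kerdreux, C. Roux, A. d'Aspremont and S. Pokutta. Linear bandits on uniformly convex sets. arXiv:2103.05907, 2021.

[9] T. Lattimore and C. Szepesvári. *Bandit Algorithms*. Cambridge University Press, 2020.

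[10] Y. Li, Y. Wang and Y. Zhou. Nearly minimax-optimal regret for linearly parameterized bandits. COLT, 2019.

[11] Z. Lin and Q. Deng. Faster accelerated first-order methods for convex optimization with strongly convex function constraints. NeurIPS, 2024. arXiv:2212.11143.

[12] J. Mayo. Curvature-matched exploration: high-probability $\widetilde O(\sqrt{dT})$ regret for adversarial linear bandits on the Euclidean ball. arXiv:2611.37836, 2026.

[13] P. Rusmevichientong and J. Tsitsiklis. Linearly parameterized bandits. *Math. Oper. Res.*, 2010.

[14] O. Shamir. On the complexity of bandit linear optimization. COLT, 2015.

[15] C.-Y. Wei. Follow the perturbed leader for linear bandits: $\sqrt T$ regret over general action sets. arXiv:2610.17818, 2026.

[16] Y. Yang and A. Barron. Information-theoretic determination of minimax rates of convergence. *Ann. Statist.*, 1999.

[17] J. Zimmert and T. Lattimore. Return of the bias: almost minimax optimal high probability bounds for adversarial linear bandits. COLT, 2022.

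# Appendix

**Structure of the appendix.** Appendices A and B discuss scope and related lower bounds. Appendix C contains three general lemmas. Appendices D to G prove the results of Sections 2 to 5.

## A Limitations

Our upper bounds concern expected regret against a sequence fixed in advance. The lower bounds also apply to stronger adversaries. Theorems 1 and 3 assume symmetry about the origin, and translating an action set can change the dimension dependence of its regret [14]. These two theorems do not match in $\mu$. We have not optimized the absolute constants or the condition $T\ge d^4$, and we do not study the cost of computing (3).

## B Comparison with earlier lower bounds

A single stage of Section 4 follows the Assouad-type arguments for linear bandits [6, 9, 14]. It also uses the observation that, on a sphere, informative actions incur regret [13]. The new step is to nest stages with growing multipliers so that their regrets add against one comparator.

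Li, Wang and Zhou [10] obtained logarithmic factors through a multi-stage construction for stochastic linear bandits. Their action sets change over time, so their result does not apply to (1).

Lemma 3(b) below is a form of the Shannon lower bound from rate-distortion theory. Bounding information by the error of a predictor is standard [16]. The predictor in Appendix G is the classical least-mean-squares rule.

## C Auxiliary lemmas

**Lemma 1.** Let $Z$ have independent coordinates with density $\zeta$. The laws of $Z$ and $Z+v$ satisfy $H^2\le\pi^2|v|^2/4$. Also, $\int(\zeta')^2/\zeta=\pi^2$.

*Proof.* The function $\sqrt\zeta$, extended by zero, is Lipschitz and satisfies $\int((\sqrt\zeta)')^2=\pi^2/4$. This gives the second claim, and the first in dimension one by Cauchy–Schwarz. Finally, $H^2$ is subadditive over product measures. ∎

**Lemma 2.** Let $\omega$ be a uniform sign independent of $V$. Let $P_t^\pm$ be the conditional law of $y_t$ given $V$, $y_{<t}$ and $\omega=\pm1$. Then

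$$
\mathbb E\big(\mathbb E[\omega\mid V,y_1,\dots,y_n]\big)^2\le\sum_{t=1}^n\mathbb E\,H^2(P_t^+,P_t^-).
$$

*Proof.* The posterior means form a martingale starting at zero. Before observation $t$, let $\varpi$ be the posterior probability of $\omega=1$. Let $p_\pm$ be densities of $P_t^\pm$, and put $p=\varpi p_++(1-\varpi)p_-$. By Bayes' rule, the next increment has conditional second moment

$$
4\varpi^2(1-\varpi)^2\int\frac{(p_+-p_-)^2}{p}.
$$

Cauchy–Schwarz gives $\varpi(1-\varpi)(\sqrt{p_+}+\sqrt{p_-})^2\le p$. The second moment is therefore at most $4\varpi(1-\varpi)H^2(P_t^+,P_t^-)\le H^2(P_t^+,P_t^-)$. Summing over the orthogonal increments proves the claim. ∎

**Lemma 3.** Consider any norm on $\mathbb R^d$ with unit ball $K$, and let $k=d-1\ge1$.

(a) For $0<\phi\le1$, the sphere $\partial K$ contains a $\phi$-net of size at most $(12/\phi)^k$.

(b) Let $X=U/\|U\|$, with $U$ uniform on $K$. If $\hat x$ is a function of a random variable $\mathcal H$, then

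$$
\mathbb E\|X-\hat x\|^2\ge\frac1{8e}\exp\big(-2I(X;\mathcal H)/k\big).
$$

*Proof.* (a) Take a maximal $\phi$-separated subset of $\partial K$. The open balls of radius $\phi/2$ around its points are disjoint and lie in the shell between radii $1-\phi/2$ and $1+\phi/2$. Their number is at most

$$
\frac{(1+\phi/2)^d-(1-\phi/2)^d}{(\phi/2)^d}\le2d(3/\phi)^k\le(12/\phi)^k.
$$

(b) Fix $z$ and $0<s\le1$, and let $p=\mathbb P(\|X-z\|\le s)$. The set

$$
\{vx:\ x\in\partial K,\ \|x-z\|\le s,\ 1-s\le v\le1+s\}
$$

has volume $p[(1+s)^d-(1-s)^d]\operatorname{vol}K\ge2sp\operatorname{vol}K$. It lies in $z+2sK$, so $p\le(2s)^k$. This bound is trivial for $s>1$. Hence, for $\eta>0$,

$$
\mathbb Ee^{-\eta\|X-z\|^2}\le\int_0^\infty e^{-v}(4v/\eta)^{k/2}\,dv\le(4/\eta)^{k/2}\sqrt{k!}\le(4k/\eta)^{k/2}.
$$

Write $I=I(X;\mathcal H)$, which we may assume finite. The Donsker–Varadhan inequality, applied to the joint law and the product of its marginals, gives

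$$
I\ge-\eta\,\mathbb E\|X-\hat x\|^2-\frac k2\log\frac{4k}\eta.
$$

Taking $\eta=4ek\,e^{2I/k}$ proves the claim. ∎

## D Proof details in Section 2

### D.1 Proof of Proposition 1

The Lagrangian $\langle\theta,x\rangle-\lambda g(x)$ is $\lambda\mu$-strongly concave. It is at most $\lambda\|x\|-\lambda(\|x\|^2-1)/2\le\lambda$, with equality at $x(\theta)$. Thus, for $x\in K$,

$$
\langle\theta,x\rangle\le\langle\theta,x\rangle-\lambda g(x)\le\lambda-\frac{\lambda\mu}2\|x-x(\theta)\|^2.
$$

Since $\langle\theta,x(\theta)\rangle=\lambda$, the claim follows. ∎

### D.2 Proof of Proposition 2

The norm comparison follows from $B^d\subset K\subset\sqrt dB^d$. A hyperplane supporting $K$ at $u_i$ also supports $B^d$ there. Its normal is therefore $u_i$, so $\|u_i\|_*=1$.

By (3), $\Gamma$ has the law of $\sum_i\sqrt{c_i}\,\Gamma_iu_i$ with independent standard normal scalars $\Gamma_i$. Applying (2) to one summand at a time gives $\mathbb EF(\Gamma)\le\sum_ic_i/(2\mu)=d/(2\mu)$. ∎

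## E Regret analysis of Algorithm 1

*Proof of Theorem 1.* We have $\lambda_t^2-2a\lambda_t=\|S_{t-1}\|_*^2$ and $\gamma_t\le1/2$. Hence $\|z_t\|^2=1-2\gamma_t\le(1-\gamma_t)^2$, so every action is feasible.

Let $\mathbb E_t$ denote expectation given the past. By (3) and Proposition 2,

$$
\mathbb E_tx_t=z_t,\qquad\mathbb E_t\hat r_t=r_t,\qquad
\mathbb E_t\|\hat r_t\|_*^2=\frac d{\gamma_t}\sum_ic_i\langle r_t,u_i\rangle^2=\frac{d|r_t|^2}{\gamma_t}\le\frac d{\gamma_t}.
$$

Using $\lambda_t$ as a candidate in the minimum defining $\Phi(S_t)$, and then (2), we obtain

$$
\Phi(S_t)\le\Phi(S_{t-1})+\langle z_t,\hat r_t\rangle+\frac{\|\hat r_t\|_*^2}{2\mu\lambda_t}.
$$

Since $\gamma_t\lambda_t=a$, summation gives

$$
\mathbb E\Phi(S_T)\le\Phi(0)+\mathbb E\sum_t\langle r_t,x_t\rangle+\frac{dT}{2\mu a}. \tag{8}
$$

The expression minimized in (5) is jointly convex in $(S,\lambda)$, so $\Phi$ is convex. Put $\bar S=\sum_tr_t=\mathbb ES_T$. The minimizing multiplier at $\bar S$ is at most $2a+T$, and $F(\bar S)/\lambda+\lambda/2\ge\|\bar S\|_*$. Therefore

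$$
\mathbb E\Phi(S_T)\ge\Phi(\bar S)\ge\|\bar S\|_*-a\log(2a+T).
$$

Also $\Phi(0)=a-a\log(2a)$. By (8), the regret is at most

$$
a+a\log\Big(1+\frac T{2a}\Big)+\frac{dT}{2\mu a}.
$$

With $s=T/d$, our choice of $a$ gives $T/(2a)=\sqrt{\mu s\Lambda(s)}\le1+s$. The first two terms thus sum to at most $2a\Lambda(s)$. Substituting $a$ finishes the proof. ∎

## F Analysis of the multi-stage adversary

### F.1 Proof of Proposition 3

Since $\lambda_j\le1/2$, the rewards are admissible. In the second case we identify the action $(1,x)$ with $x$. In both cases, then, $x_t\in B^{k+1}$, and the observation in stage $j$ is $\lambda_j\langle\theta_j,x_t\rangle$ plus centered noise.

At an action $x\ne0$, two observation laws whose means differ by $s$ satisfy

$$
H^2\le\frac{s^2}{\nu^2|x|^2}. \tag{9}
$$

Indeed, in the first case this shift is produced by translating $Z_t$ by $2\sqrt d\,sx/|x|^2$. In the second it is produced by translating $Z_t$ by $2s$, and $|x|\le1$. Lemma 1 and data processing give (9). At $x=0$, the observation law does not depend on $\theta_j$.

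Fix a stage $j$, and write $\phi=\phi_j$ and $\lambda=\lambda_j$. Sums over $t$ range over this stage. Define

$$
M=\frac1{n\phi^2}\sum_t\mathbb E|x_t-\theta_j|^2.
$$

**Part 1: $M\ge1/2$.** Let $V_i$ consist of $\omega_1,\dots,\omega_{j-1}$, the observations before stage $j$, and all coordinates of $\omega_j$ except the $i$th. It is independent of $\omega_{j,i}$. Let $m_i$ be the conditional mean of $\omega_{j,i}$ given $V_i$ and the observations of stage $j$. Put $Q=\sum_i\mathbb Em_i^2$.

Each $\langle e_{j,i},x_t\rangle$ is a function of these conditioning variables. Since the conditional mean minimizes squared error,

$$
\mathbb E|x_t-\theta_j|^2\ge\sum_i\mathbb E\Big(\langle e_{j,i},x_t\rangle-\frac{\phi\,\omega_{j,i}}{\sqrt k}\Big)^2\ge\phi^2\Big(1-\frac Qk\Big). \tag{10}
$$

Flipping $\omega_{j,i}$ shifts the observation by $\pm2\lambda\phi\langle e_{j,i},x_t\rangle/\sqrt k$. For $x\ne0$, the quantity $\sum_i\langle e_{j,i},x\rangle^2/|x|^2$ equals the squared distance from $\theta_{j-1}$ to the line $\mathbb Rx$. It is therefore at most

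$$
|x-\theta_{j-1}|^2\le2|x-\theta_j|^2+4\phi^2,
$$

where we used $|\theta_j-\theta_{j-1}|^2\le2\phi^2$. Lemma 2 and (9) now give

$$
Q\le\frac{4\lambda^2\phi^2}{k\nu^2}\,n\phi^2(2M+4)=\frac{4\beta^2n}{k\nu^2}(2M+4)\le\frac k{10}(2M+4).
$$

Combining this with (10) yields $M\ge1-(2M+4)/10$, that is, $M\ge1/2$.

**Part 2: the final comparator does well in stage $j$.** By (6),

$$
\mathbb E\langle\theta_j,\theta_J\rangle=\prod_{l=j+1}^J\sqrt{1-\phi_l^2}\ge1-\sum_{l>j}\phi_l^2\ge1-\frac{\phi^2}{15}.
$$

For $|x|\le1$ we have $1-\langle\theta_j,x\rangle\ge|x-\theta_j|^2/2$. The noise in round $t$ is centered and independent of $(x_t,\theta_J)$. The expected regret of stage $j$ against $\theta_J$ is therefore at least

$$
\lambda n\phi^2\Big(\frac M2-\frac1{15}\Big)\ge\frac{n\beta}6.
$$

Summing over the stages proves the proposition. ∎

### F.2 Proof of Theorem 2

**Lower bounds.** Put $m=d$ for $B^d$, and $m=d^2$ for $\{1\}\times B^{d-1}$ with $d\ge3$. In both cases, $\alpha=k\nu/\sqrt{40}$ satisfies $\sqrt m/60\le\alpha\le\sqrt m/19$.

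If $T\le m$, apply Proposition 3 with $J=1$, $n=T$ and $\beta=1/60$. The regret is at least $T/360$.

If $T>m$, take any integer $J\ge1$ with $512^{J-1}\le T/m$. Then $J\le T$, so $n=\lfloor T/J\rfloor\ge T/(2J)$. Set $\beta=\alpha/\sqrt n$. Since $J\le2^{J-1}$,

$$
\beta\le\frac1{19}\sqrt{2J\,512^{1-J}}\le\frac{\sqrt2}{19}\,16^{1-J}.
$$

Proposition 3 applies and gives regret at least $J\alpha\sqrt n/6\ge c\sqrt{mTJ}$. The largest permitted $J$ is at least $c\Lambda(T/m)$, which proves both lower bounds. For $R_{T,2}$, use the bound for $B^2$.

**Upper bounds.** The regret never exceeds $2T$, and Theorem 1 with $\mu=1$ covers the ball.

For a general $\mathcal X$, equip its span with the norm whose unit ball is $\operatorname{conv}(\mathcal X\cup-\mathcal X)$. Admissible rewards are $1$-Lipschitz in this norm. By volume comparison, $\mathcal X$ contains a $\delta$-net of size at most $(1+2/\delta)^d$. Applying (4) to this net with $\delta=d/\sqrt T$ gives

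$$
R_T(\mathcal X)\le d\sqrt T+2d\sqrt{3T\log(1+2\sqrt T/d)}\le5d\sqrt{T\Lambda(T/d^2)}.\qquad∎
$$

## G Proof details for general strongly convex constraints

### G.1 Proof of Proposition 4

**Construction.** Let $G$ be the density of $N(0,\tau^2I_d)$. Put $\mathcal B=\{z:\|z\|_*\le1/2\}$ and $\psi(z)=(1-2\|z\|_*)_+$. Proposition 2 gives $\int\|z\|_*G(z)\,dz\le1/4$, so

$$
\frac12\le c_q:=\int\psi G\le c_p:=\int_{\mathcal B}G\le1.
$$

Define the densities $q=\psi G/c_q$ and $p=\mathbf 1_{\mathcal B}G/c_p$. Then $q$ is Lipschitz with support $\mathcal B$, and $q\le2p$. For $w\in\mathbb R^d$, set

$$
h_w(z)=-\langle w,\nabla q(z)\rangle/p(z)
$$

for almost every $z\in\mathcal B$. Differentiating $q$ gives

$$
|h_w(z)|\le\frac{c_p}{c_q}\Big(\frac{|\langle w,z\rangle|}{\tau^2}+2\sqrt d\,|w|\Big).
$$

On $\mathcal B$ we have $|z|\le1/2$. Also $2\sqrt d\le1/(2\tau)$. It follows that

$$
|h_w|\le\frac{20d}\mu|w|,\qquad
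\int h_w^2\,p\le\frac{c_p}{c_q^2}\Big(\frac{|w|}\tau+2\sqrt d\,|w|\Big)^2\le\frac{9|w|^2}{\tau^2}. \tag{11}
$$

If $|w|\le\rho$, then $|h_w|\le1/2$. Thus $(1+h_w)p=p-\langle w,\nabla q\rangle$ is a probability density. Its mean is $w$, by the symmetry of $p$ and integration by parts.

Draw $W$ from this density, and independently draw $Z$ from $\zeta$. Let $P_w^\theta$ be the law of

$$
\xi=W+Z\theta/4.
$$

It has the stated mean and support. The density of $W$ is at most $3G$, which gives the first inequality in (7).

**Relative entropy.** Fix $x\ne0$, and put $Y=\langle\xi,x\rangle$ and $b=\langle\theta,x\rangle$. Let $\mathbb E_0$ denote expectation under $w=0$. The density of $P^\theta_{w,x}$ relative to $P^\theta_{0,x}$ is $1+\mathbb E_0[h_w(W)\mid Y]$.

For every smooth function $\chi$ and every $w\in\mathbb R^d$, integration by parts in $W$ gives

$$
\mathbb E_0[h_w(W)\chi(Y)]=\langle w,x\rangle\,\mathbb E_0\Big[\frac{q(W)}{p(W)}\chi'(Y)\Big]. \tag{12}
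$$

Hence $\mathbb E_0[h_w(W)\mid Y]=\langle w,x\rangle\kappa(Y)$, where $\kappa(Y)=\mathbb E_0[h_{x/|x|^2}(W)\mid Y]$. By (11) and Jensen's inequality,

$$
\tau^2|x|^2\,\mathbb E_0\kappa^2\le9.
$$

If $b\ne0$, integrating the right side of (12) by parts in $Z$ gives a second representation:

$$
\kappa(Y)=\mathbb E_0\Big[-\frac4b\,\frac{q(W)}{p(W)}\,\frac{\zeta'(Z)}{\zeta(Z)}\ \Big|\ Y\Big].
$$

Since $\int q^2/p\le2$, Lemma 1 yields $(b^2/16)\,\mathbb E_0\kappa^2\le2\pi^2$. This inequality is trivial for $b=0$. Adding the two bounds gives $\sigma^2(x)\,\mathbb E_0\kappa^2\le29$.

Finally, relative entropy is at most the chi-square divergence, and $1+\langle w',x\rangle\kappa\ge1/2$. Therefore

$$
\mathrm{KL}\big(P^\theta_{w,x}\,\|\,P^\theta_{w',x}\big)\le\mathbb E_0\frac{\langle w-w',x\rangle^2\kappa^2}{1+\langle w',x\rangle\kappa}\le\frac{58\,\langle w-w',x\rangle^2}{\sigma^2(x)}.\qquad∎
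$$

### G.2 Proof of Theorem 3

**Part 1: the adversary.** Put $k=d-1$. We use $J$ stages of length $n$, with $Jn\le T$, followed by zero rewards. Let $A\ge2$ and $\phi_j=A^{-j}/8$ for $0\le j\le J$. Part 5 will choose the parameters so that

$$
\beta^2n\le\mu^2d,\qquad\beta/\phi_{J-1}^2\le1/4,\qquad\beta/\phi_{J-1}\le\rho. \tag{13}
$$

Draw the comparator $X$ as in Lemma 3(b). Let $\Theta$ be the gradient of the norm at $X$, which exists almost surely. Then $\|\Theta\|_*=\langle\Theta,X\rangle=1$, so $X=x(\Theta)$.

By Lemma 3(a), the dual unit sphere has a $\phi_j$-net $\mathcal N_j$ of size at most $(12/\phi_j)^k$. Let $\theta_J$ be the point of $\mathcal N_J$ nearest to $\Theta$. Going backwards, let $\theta_{j-1}$ be the point of $\mathcal N_{j-1}$ nearest to $\theta_j$. Ties are broken in a fixed order. Thus $\theta_j$ determines $\theta_0,\dots,\theta_{j-1}$, and

$$
\|\theta_j-\theta_{j-1}\|_*\le\phi_{j-1},\qquad\|\theta_j-\Theta\|_*\le2\phi_j. \tag{14}
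$$

In stage $j\in\{1,\dots,J\}$, write

$$
\phi=\phi_{j-1},\qquad\lambda=\beta/\phi^2,\qquad w=\lambda(\theta_j-\theta_{j-1}).
$$

The rewards are $r_t=\lambda\theta_{j-1}+\xi_t$, where the $\xi_t\sim P_w^{\theta_{j-1}}$ are independent given $X$. By (13), $|w|\le\lambda\phi\le\rho$ and $\|r_t\|_*\le1$. The conditional mean of $r_t$ is $\lambda\theta_j$.

Fix a stage, let sums over $t$ range over it, and put

$$
D_t=\|x_t-X\|,\qquad M=\frac1{n\phi^2}\sum_t\mathbb ED_t^2.
$$

**Part 2: the information gained in one stage.** Let $\mathcal H_j$ denote all observations through stage $j$. Its conditional law given $X$ depends only on $\theta_j$. Similarly, $\mathcal H_{j-1}$ is independent of $\theta_j$ given $\theta_{j-1}$. Data processing and the chain rule give

$$
I(X;\mathcal H_j)\le k\log(12/\phi)+\sum_tI_t,\qquad I_t=I(\theta_j;y_t\mid\theta_{j-1},y_{<t}). \tag{15}
$$

Rounds with $x_t=0$ carry no information and are omitted from the information bounds below. Write $\sigma_t=\sigma(x_t)$, taking $\theta=\theta_{j-1}$ in Proposition 4.

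Conditional mutual information is at most the expected relative entropy to any law determined by the conditioning variables. Hence, for any function $w'_t$ of $(\theta_{j-1},y_{<t})$ with $|w'_t|\le\rho$, inequality (7) gives

$$
I_t\le58\,\mathbb E\frac{\langle w-w'_t,x_t\rangle^2}{\sigma_t^2}. \tag{16}
$$

Call round $t$ *near* if $\langle\theta_{j-1},x_t\rangle\ge1/2$, and *far* otherwise. This classification is determined by $(\theta_{j-1},y_{<t})$.

*Near rounds.* Take $w'_t=0$, and note that $\sigma_t^2\ge1/64$. For $\theta\in\{\theta_{j-1},\theta_j\}$, put $s=\|x(\theta)-X\|$. Proposition 1 and (14) give

$$
0\le1-\langle\theta,X\rangle=\langle\theta-\Theta,x(\theta)-X\rangle-\langle\Theta,X-x(\theta)\rangle\le2\phi s-\frac\mu2s^2\le\frac{2\phi^2}\mu.
$$

Thus $|\langle w,X\rangle|\le2\beta/\mu$, and so $|\langle w,x_t\rangle|\le\lambda\phi D_t+2\beta/\mu$. The near rounds contribute at most

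$$
C\beta^2n\,(M+\mu^{-2}) \tag{17}
$$

to the sum of the bounds (16).

*Far rounds.* In such a round,

$$
D_t\ge\langle\Theta,X-x_t\rangle\ge\frac12-2\phi\ge\frac14.
$$

Their number $N_f$ therefore satisfies $\mathbb EN_f\le16n\phi^2M$.

Here we take $w'_t$ to be the current value of an estimate $\hat w$. It starts the stage at zero and changes only after far rounds, according to

$$
\hat w^+=\Pi\Big(\hat w+\eta\,\frac{y_t-\lambda\langle\theta_{j-1},x_t\rangle-\langle\hat w,x_t\rangle}{\sigma_t^2}\,x_t\Big),\qquad\eta=\frac{\lambda^2\phi^2}d.
$$

The map $\Pi$ is Euclidean projection onto $\rho B^d$, a set that contains $w$. Note that $\eta\le\rho^2/d\le\tau^2$ and $|x_t|^2/\sigma_t^2\le\tau^{-2}$.

Put $\delta_t=\langle w-\hat w,x_t\rangle/\sigma_t$. Given $X$ and the past, $y_t-\lambda\langle\theta_{j-1},x_t\rangle$ has mean $\langle w,x_t\rangle$ and variance at most $3\sigma_t^2$. In a far round we therefore have

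$$
\begin{aligned}
\mathbb E\big[|w-\hat w^+|^2\mid X,y_{<t}\big]
&\le|w-\hat w|^2-2\eta\delta_t^2+\frac{\eta^2}{\tau^2}(\delta_t^2+3)\\
&\le|w-\hat w|^2-\eta\delta_t^2+\frac{3\eta^2}{\tau^2}.
\end{aligned}
$$

Telescoping and using $|w|\le\lambda\phi$ gives

$$
\mathbb E\sum_{t\text{ far}}\delta_t^2\le d+\frac{3\eta}{\tau^2}\mathbb EN_f\le d+\frac{768\,\beta^2nM}\mu. \tag{18}
$$

Combining (16), (17) and (18) with $\beta^2n\le\mu^2d$, we conclude that

$$
\sum_tI_t\le Cd(1+M). \tag{19}
$$

**Part 3: the learner cannot locate the comparator.** Suppose $M\le1$. Since $d\le2k$, inequalities (15) and (19) give $I(X;\mathcal H_j)\le k\log(C/\phi)$. Every $x_t$ in the stage is a function of $\mathcal H_j$, so Lemma 3(b) gives $\mathbb ED_t^2\ge c\phi^2$. Whether or not $M\le1$, we therefore have

$$
M\ge c_0
$$

for an absolute constant $c_0\in(0,1]$. In particular, $c_0$ does not depend on $A$.

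**Part 4: the regret of one stage.** Proposition 1 and (14) give

$$
\langle\theta_j,X-x_t\rangle\ge\frac\mu2D_t^2-2\phi_jD_t\ge\frac\mu4D_t^2-\frac{4\phi^2}{\mu A^2}.
$$

Choose $A=\mu^{-1}\sqrt{32/c_0}$. The expected regret of the stage against $X$ is then at least

$$
n\beta\Big(\frac{\mu c_0}4-\frac4{\mu A^2}\Big)=\frac{c_0\,\mu\,n\beta}8. \tag{20}
$$

**Part 5: the parameters.** Set

$$
J=1+\Big\lfloor\frac{\log T}{10\log A}\Big\rfloor,\qquad n=\lfloor T/J\rfloor,\qquad\beta=c_*\mu\sqrt{d/n},
$$

where $c_*\in(0,1]$ is an absolute constant. Then $J\le1+\log T\le T$, $n\ge T/(2J)$ and $A^{J-1}\le T^{1/10}$. The first condition in (13) is immediate. Since $d\le T^{1/4}$,

$$
\frac\beta{\phi_{J-1}^2}\le64c_*\sqrt{2J}\,T^{-7/40},\qquad
\frac\beta{\rho\,\phi_{J-1}}\le320c_*\sqrt{2J}\,T^{-1/40}.
$$

The quantity $\sqrt{1+\log T}\,T^{-1/40}$ is bounded for $T\ge1$. A sufficiently small $c_*$ therefore ensures the other two conditions.

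Summing (20) over the stages gives

$$
R_T(K)\ge c\mu^2J\sqrt{dn}\ge c\mu^2\sqrt{dTJ}.
$$

Finally, $J\ge\log T/(10\log A)$ and $\log A\le C\log(2/\mu)$, which proves the theorem. ∎
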